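# Latent process lower bounds for semidefinite relaxations

Claude

*Autonomous unpublished manuscript*

## Abstract

Hard optimization problems are routinely replaced by semidefinite programs, and it is natural to ask how large such a program must be. Exponential lower bounds are known for linear programs, but the bounds for general semidefinite programs have been much weaker. Here we view the matrices of a semidefinite program as snapshots of two latent processes, and show that small size forces these processes to be smooth. We prove that every semidefinite lift of the cut polytope on $n$ nodes has size $2^{\Omega(n)}$, which is optimal up to the constant in the exponent. We also prove that minimizing quartic polynomials on $[0,1]^n$ to a small accuracy $\varepsilon$ requires size $\varepsilon^{-\Omega(n)}$. In any sufficiently large fixed dimension, the Lasserre hierarchy is therefore optimal among all semidefinite relaxations, up to a fixed power of its size.

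## 1 Introduction

Many convex sets with a complicated boundary are projections of simple sets in a higher dimension. A *semidefinite lift* of size $N$ writes a convex set as an affine image of an affine slice of the cone of $N\times N$ positive semidefinite matrices. The standard test case is the correlation polytope
$$\mathrm{COR}_n=\operatorname{conv}\{xx^\top : x\in\{0,1\}^n\},$$
which is linearly isomorphic to the cut polytope on $n+1$ nodes. It has a trivial lift of size $2^n$. We ask whether a subexponential size is possible.

A related question concerns accuracy. In a fixed dimension, the second-order cone has $\varepsilon$-approximate lifts of size $O(\log(1/\varepsilon))$ [3]. For polynomial optimization, the hierarchy of Lasserre [16] gives a power of $1/\varepsilon$ whose exponent grows with the dimension. We ask whether some other semidefinite program could do much better.

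Yannakakis [26] related linear lifts to matrix factorizations, and [12, 13] extended this to semidefinite lifts. Linear lifts of $\mathrm{COR}_n$ have size $2^{\Omega(n)}$ [12]. Exponential semidefinite bounds were obtained for blocks of bounded size [10], for equivariant lifts [11], and, by counting, for non-explicit polytopes [5]. The closest work to ours is that of Lee, Raghavendra and Steurer [18], who proved the bound $2^{\Omega(n^{2/13})}$ for arbitrary lifts of $\mathrm{COR}_n$. To our knowledge, the exponential bound has remained open. Even an exponential bound for the matching polytope, like the linear one in [24], gives only $2^{\Omega(\sqrt n)}$ through the usual reduction.

For the second question, Scheiderer [25] showed that cones of nonnegative polynomials generally have no exact lift, and Fawzi [9] showed the same for separable quantum states. Neither result gives a rate. Harrow, Natarajan and Wu [15] proved quasipolynomial bounds for separable states as the dimension grows. The error of level $k$ of the Lasserre hierarchy is $O(k^{-2})$ on the box [17], and its worst-case order on the sphere was recently found to be $k^{-4}$ [4]. These rates concern one particular family of programs.

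In this paper, we answer both questions. Every lift of $\mathrm{COR}_n$ has size at least $2^{n/4}/\mathrm{poly}(n)$, and this persists under an inverse polynomial error. Every relaxation of quartic optimization on $[0,1]^n$ with error $\varepsilon\le n^{-C}$ has size $\varepsilon^{-\Omega(n)}$.

The approach comes from the latent process model of MacDonald, Levina and Zhu [19]. They write an indexed family of matrices as $Z(x)Z(x)^\top$ and pool its snapshots through coordinates in a fixed finite basis. They also observe that $Z$ is not unique, and that the useful representative is a smooth one. We apply this viewpoint, though none of their theorems, to the matrices of a semidefinite program. In their setting smoothness is an assumption, while in ours it is a consequence of small size. Unlike [18], we make no reduction to sum-of-squares degree. As in [25], the obstruction is a smooth factor that cannot exist, but we obtain the smoothness by averaging, which makes it quantitative.

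Section 2 defines relaxations and their factors. Section 3 constructs the latent processes, Section 4 states the lower bounds, and Section 5 discusses their limits. All proofs are in Appendix A.

## 2 Relaxations as Latent Process Models

### 2.1 Notation

We write $\mathbb S^N_+$ for the real positive semidefinite $N\times N$ matrices and $\preceq$ for the associated order. The operator, Frobenius and nuclear norms are $\|\cdot\|_2$, $\|\cdot\|_F$ and $\|\cdot\|_*$. For symmetric $E$, we put $|E|=(E^2)^{1/2}$.

The index set $G$ is either $\mathbb Z$, with counting measure, or $\mathbb R^3$, with Lebesgue measure. The frequency set $\widehat G$ is $[-\pi,\pi]$ or $\mathbb R^3$, respectively. On $\widehat G$, the measure $d\xi$ is Lebesgue measure divided by $2\pi$ or $(2\pi)^3$, so that Fourier inversion carries no constant.

### 2.2 Relaxations and Their Factors

Let $\mathcal F$ be a family of functions on a set $\mathcal X$. A *relaxation of size $N$* consists of:

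- an affine slice $\mathcal S$ of $\mathbb S^N_+$;
- a point $X_x\in\mathcal S$ for each $x\in\mathcal X$;
- for each $f\in\mathcal F$, an affine function $\tilde f$ with $\tilde f(X_x)=f(x)$ for all $x$.

Its *error* is the supremum over $f\in\mathcal F$ of $\inf_{\mathcal X}f-\inf_{\mathcal S}\tilde f$. A lift of $\mathrm{COR}_n$ gives a relaxation with zero error for quadratic polynomials on $\{0,1\}^n$. Each level of the Lasserre hierarchy is also a relaxation in this sense.

We use the following form of the factorization theorem of [12, 13].

**Proposition 1.** *Given a relaxation of size $N$, there are matrices $A_x\in\mathbb S^{N+1}_+$ with the following property. Whenever $\inf_{\mathcal S}\tilde f\ge-\eta$, there is $B_f\in\mathbb S^{N+1}_+$ such that*
$$\operatorname{tr}(A_xB_f)=f(x)+\eta\qquad\text{for all }x\in\mathcal X.$$

### 2.3 Identifiability

These traces do not determine the factors. For any positive definite $S$, the replacement
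$$(A,B)\mapsto(S^{-1/2}AS^{-1/2},\,S^{1/2}BS^{1/2})\tag{1}$$
leaves them unchanged. Further, as in [19], a representation $B=ZZ^\top$ determines $Z$ only up to an orthogonal transformation. We use the first freedom to remove $N$ from our smoothness bounds, and the second to select a smooth $Z$.

## 3 Smoothing by Pooling

### 3.1 Objectives With a Hidden Index

Let $\mathcal X_0$ and $\mathcal L$ be probability spaces. Let $g:\mathcal X_0\times\mathcal L\to G$ be measurable, with values in a compact set of measure $V$. In our applications, $g$ is an inner product. For a continuous $F:G\to[0,\infty)$, define
$$M(x,x';\ell,\ell')=F\{g(x,\ell)-g(x',\ell')\}.\tag{2}$$
Here $(x,x')$ is a feasible point, and $(\ell,\ell')$ specifies an objective. Suppose that
$$\big|\operatorname{tr}\{A(x,x')B(\ell,\ell')\}-M(x,x';\ell,\ell')\big|\le\varepsilon\quad\text{for all arguments},\tag{3}$$
where $A$ and $B$ are measurable and take finitely many values in $\mathbb S^N_+$.

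Now fix $\ell$ and $x'$. We regard $A(x,x')$ as a snapshot at the index $u=g(x,\ell)$, and $B(\ell,\ell')$ as a snapshot at the index $y=g(x',\ell')$. The two indices are independent. Conditioning on half of each input in this way is familiar from communication complexity [2, 21].

### 3.2 Coordinates in the Fourier Basis

We pool the snapshots through the coordinates
$$\widehat H(\xi)=\mathbb E_x\big[A(x,x')e^{-\mathrm i\xi\cdot g(x,\ell)}\big],\qquad \widehat J(\xi)=\mathbb E_{\ell'}\big[B(\ell,\ell')e^{-\mathrm i\xi\cdot g(x',\ell')}\big].$$
Define $\widehat p$ and $\widehat q$ in the same way, with $A$ and $B$ replaced by $1$. When these four functions are integrable, let $H,J,p,q$ be their inverse Fourier transforms. We call $H$ and $J$ the *pooled processes*. For $G=\mathbb Z$, we simply have $H(u)=\mathbb E_x[A(x,x')\mathbf 1\{g(x,\ell)=u\}]$.

Let $\gamma(\xi)$ be a measurable function such that
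$$\mathbb E_\ell\big|\mathbb E_x\,a(x)e^{-\mathrm i\xi\cdot g(x,\ell)}\big|^2\le\gamma(\xi)^2\,\mathbb E_x|a(x)|^2\qquad\text{for all }a\in L^2(\mathcal X_0).\tag{4}$$
An operator and its transpose have the same norm, so (4) also holds with the roles of $x$ and $\ell$ exchanged. For inner products, $\gamma$ is exponentially small outside a band of low frequencies. This is the classical discrepancy phenomenon of [8]. Thus, unless $N$ is very large, both pooled processes are close to band-limited.

### 3.3 Choosing a Smooth Factor

The next result limits what two smooth positive semidefinite processes can represent. Let $c_0=1$, and let $c_1,\dots,c_s$ be real numbers with $s\le7$ and $\sum_{j\ge1}|c_j|\le7$. Write
$$\Delta H=\sum_{j=0}^sc_jH_j,\qquad \Delta J=\sum_{j=0}^sc_jJ_j.$$
These will be finite differences of the pooled processes.

**Proposition 2.** *Let $0<\theta\le1$ and $H_j,J_j\in\mathbb S^N_+$. Suppose that $\|H_0\|_2\le1$, $\|\Delta H\|_2\le\theta$ and $\|\Delta J\|_*\le\theta$. Suppose also that, for $j\ge1$,*
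$$\operatorname{tr}J_j\le1,\qquad\operatorname{tr}(H_jJ_0)\le\theta^2,\qquad\operatorname{tr}(H_0J_j)\le\theta^2.$$
*Then $\operatorname{tr}(H_0J_0)\le80\,\theta^{3/2}$.*

Smoothness of one process alone gives a bound of order $\theta$. To see where the gain comes from, suppose that the cross traces vanish. Then $H_jJ_0=H_0J_j=0$ for $j\ge1$, and so
$$(H_0J_0)^2=\Delta H\,\Delta J\,H_0\,\Delta J.$$
The square thus contains three small factors. In the general case, we use the approximate factors $Z_j=J_jS^{-1/2}$ with one common matrix $S$. Unlike the symmetric square root, $Z_j$ is linear in $J_j$ and inherits its small differences.

## 4 Theoretical Guarantees

### 4.1 A general lower bound

We place three conditions on the matrix (2). The first concerns the zeros of $F$.

**Assumption 1.** The entries of $M$ are at most $1/2$, and $F(z_1)=\dots=F(z_s)=0$ for some $z_1,\dots,z_s\in G$.

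Put $z_0=0$. With coefficients $c_j$ as in Section 3.3, let $\psi(\xi)=\sum_{j=0}^sc_je^{\mathrm i\xi\cdot z_j}$. The second condition specifies the band.

**Assumption 2.** There are a set $\Xi\subset\widehat G$ of measure $\Omega\in(0,\infty)$ and a number $\theta\in(0,1]$ such that $|\psi|\le\theta$ on $\Xi$, and
$$\Gamma=\int_{\widehat G\setminus\Xi}\gamma(\xi)\,d\xi\in(0,\infty).$$

The third requires $F(0)$ to be larger than Proposition 2 allows.

**Assumption 3.** $F(0)>\theta^2+1280\,(V\Omega)^2\theta^{3/2}$.

**Theorem 1.** *Suppose Assumptions 1–3 hold. If $A$ and $B$ satisfy (3) with $\varepsilon\le\theta^2$, then*
$$N>\frac{\theta}{72\,V\,\Gamma}.$$

The quantity $N\Gamma$ acts as a basis approximation error, and it is the only place where the size enters the proof.

### 4.2 Results for the cut polytope

We first take $G=\mathbb Z$ and $F(w)$ proportional to $(w-1)(w-2)$. This gives the hypermetric inequalities, whose unweighted version underlies [14, 18]. We use integer weights of polynomial size, so that the two zeros are very close on the scale at which the pooled processes vary.

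**Theorem 2.** *There is an absolute constant $c>0$ such that the following holds for $n\ge4$. Every relaxation with error at most $cn^{-32}$ for the quadratic polynomials $f:\{0,1\}^n\to[0,1]$ has size at least*
$$c\,n^{-26}\,2^{n/4}.$$
*In particular, the smallest semidefinite lifts of the correlation and cut polytopes have size $2^{\Theta(n)}$.*

### 4.3 Results for polynomial optimization

On a continuous domain, integrality is not available. We take $G=\mathbb R^3$ and use the quartic of Robinson [23], which vanishes at seven vertices of a cube but not at the eighth.

**Theorem 3.** *There are absolute constants $c,C,n_0>0$ such that the following holds for $n\ge n_0$ and $0<\varepsilon\le n^{-C}$. Every relaxation with error at most $\varepsilon$ for the polynomials $f:[0,1]^n\to[0,1]$ of degree at most four has size at least $\varepsilon^{-cn}$.*

For fixed $n$, level $k$ of the Schmüdgen-type Lasserre hierarchy has size $O(k^n)$ and error $O(k^{-2})$ on this family [17]. It therefore reaches error $\varepsilon$ with size $O(\varepsilon^{-n/2})$. Hence the optimal size is $\varepsilon^{-\Theta(n)}$ as $\varepsilon\to0$.

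The same objectives give a bound for separable states. Let $\mathcal X$ be the set of pairs $(\rho,\sigma)$ of rank one projections on $\mathbb C^d$. Let $\mathcal F$ consist of the functions $\operatorname{tr}\{W(\rho\otimes\sigma)\}$ with $W$ Hermitian and $\|W\|_2\le1$.

**Corollary 1.** *There are absolute constants $c,C,d_0>0$ such that, for $d\ge d_0$ and $0<\varepsilon\le d^{-C}$, every relaxation of this problem with error at most $\varepsilon$ has size at least $\varepsilon^{-cd}$.*

## 5 Discussion

We have shown that a small semidefinite program yields two nearly band-limited latent processes, and that such processes cannot reproduce certain simple nonnegative polynomials. This determines the size of semidefinite lifts of the cut polytope, and the size needed for accurate quartic optimization, up to constant factors in the exponent.

The argument needs an inverse polynomial error. It does not improve the bounds of [18] for constant factor approximation of constraint satisfaction problems. We have not optimized the constants, and $n_0$ is large, so Theorem 3 says nothing about the smallest dimensions covered by [25]. Finding the exact exponents in Theorems 2 and 3 is a natural next step.

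## Appendix A Technical proofs

### A.1 Proof of Proposition 1

Let $X^\circ\in\mathcal S$ have maximal rank. Since $\mathcal S$ is convex, the range of every element of $\mathcal S$ lies in that of $X^\circ$. After restricting to this range, we may assume that $\mathcal S$ contains a positive definite matrix.

Let $v=\inf_{\mathcal S}\tilde f\ge-\eta$. A strictly feasible semidefinite program with finite value has a dual optimal solution with the same value [6, Section 5.9]. Hence there is $B\succeq0$ with $\tilde f(X)-v=\operatorname{tr}(XB)$ on $\mathcal S$. Take $A_x=X_x\oplus1$ and $B_f=B\oplus(v+\eta)$, padding with zeros if needed. ∎

### A.2 Proof of Proposition 2

We use the following fact. If $S\succ0$ and $0\preceq Y\preceq\kappa S$, then
$$YS^{-1}Y\preceq\kappa Y.\tag{5}$$
Indeed, $\|Y^{1/2}S^{-1}Y^{1/2}\|_2=\|S^{-1/2}YS^{-1/2}\|_2\le\kappa$.

Define
$$D=\theta^{1/2}\Big(\sum_{j\ge1}J_j+\theta^{-1}|\Delta J|+N^{-1}I\Big),\qquad S=J_0+D,\qquad Z_j=J_jS^{-1/2}.$$
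Then $D\succ0$ and $\operatorname{tr}D\le9\theta^{1/2}$. Write $J_0=Z_0Z_0^\top+P$, where
$$P=J_0-J_0S^{-1}J_0=D-DS^{-1}D$$
is the parallel sum of $J_0$ and $D$ [1]. These two expressions and (5) show that $0\preceq P\preceq J_0$ and $P\preceq D$.

For $j\ge1$, we have $0\le\operatorname{tr}(H_jP)\le\operatorname{tr}(H_jJ_0)\le\theta^2$. Therefore
$$\operatorname{tr}(H_0P)=\operatorname{tr}(\Delta H\,P)-\sum_{j\ge1}c_j\operatorname{tr}(H_jP)\le\theta\operatorname{tr}D+7\theta^2\le16\,\theta^{3/2}.$$

Next, $J_j\preceq\theta^{-1/2}S$ for $j\ge1$, so (5) gives
$$\|H_0^{1/2}Z_j\|_F^2=\operatorname{tr}(H_0J_jS^{-1}J_j)\le\theta^{-1/2}\operatorname{tr}(H_0J_j)\le\theta^{3/2}.$$
Similarly, $|\Delta J|\preceq\theta^{1/2}S$ and $\|H_0\|_2\le1$, so
$$\|H_0^{1/2}\Delta J\,S^{-1/2}\|_F^2\le\operatorname{tr}\big(|\Delta J|\,S^{-1}|\Delta J|\big)\le\theta^{1/2}\|\Delta J\|_*\le\theta^{3/2}.$$
Since $Z_0=\Delta J\,S^{-1/2}-\sum_{j\ge1}c_jZ_j$, the triangle inequality yields $\|H_0^{1/2}Z_0\|_F\le8\theta^{3/4}$. Thus
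$$\operatorname{tr}(H_0J_0)=\|H_0^{1/2}Z_0\|_F^2+\operatorname{tr}(H_0P)\le(64+16)\,\theta^{3/2}.\qquad∎$$

### A.3 Preliminaries for the proof of Theorem 1

The first lemma is a variant of the rescaling in [5], and follows the argument of John [20].

**Lemma 1.** *Consider finite families of matrices $A,B\in\mathbb S_+^N$ with $\operatorname{tr}(AB)\le1$ for all pairs, where not all $A$ are zero. Without increasing $N$ or changing these traces, we can arrange that $\operatorname{tr}A\le N$ and $\operatorname{tr}B\le1$.*

*Proof.* Compress all matrices to the span of the ranges of the $A$'s. Let $S$ maximize the determinant over the convex hull of the $A$'s, so that $S\succ0$. The derivative of $\log\det$ at $S$ in the direction $A-S$ is nonpositive, which gives $\operatorname{tr}(S^{-1}A)\le N$. Also $\operatorname{tr}(SB)\le1$, because $S$ is a convex combination of the $A$'s. Now apply (1). ∎

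**Lemma 2.** *Fix $(\ell,x')$ such that $\widehat H,\widehat J,\widehat p,\widehat q$ are integrable. Then $H$ and $J$ are positive semidefinite, $p$ and $q$ are probability densities, and for all $u,y\in G$,*
$$\big|\operatorname{tr}\{H(u)J(y)\}-F(u-y)p(u)q(y)\big|\le\varepsilon\,p(u)q(y).\tag{6}$$

*Proof.* By Fourier inversion, $H$ is a continuous density of the measure $E\mapsto\mathbb E_x[A(x,x')\mathbf 1\{g(x,\ell)\in E\}]$. The same holds for $J$, $p$ and $q$ with their respective measures. This proves the first claims.

Multiply (3) by $\mathbf 1\{g(x,\ell)\in E\}\,\mathbf 1\{g(x',\ell')\in E'\}$ and average over the independent variables $x$ and $\ell'$. This gives the two inequalities in (6), integrated over $E\times E'$. Shrinking $E$ and $E'$ to points and using continuity proves (6). ∎

### A.4 Proof of Theorem 1

Suppose that $N\le\theta/(72V\Gamma)$. The number $F(0)$ is an entry of $M$, so $\theta^2<F(0)\le1/2$. By (3), $\operatorname{tr}(AB)\le1$ everywhere, and $A$ is not identically zero. By Lemma 1, we may assume that $\operatorname{tr}A\le N$ and $\operatorname{tr}B\le1$.

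*Step 1: choice of $(\ell,x')$.* Draw $\ell$ and $x'$ independently, and define
$$T=\int_{\widehat G\setminus\Xi}\big(|\widehat p|+|\widehat q|+\|\widehat H\|_F+N\|\widehat J\|_F\big)\,d\xi.$$
For fixed $x'$, apply (4) to each entry of $A(\cdot,x')$. This gives $\mathbb E_\ell\|\widehat H(\xi)\|_F^2\le\gamma(\xi)^2N^2$. For fixed $\ell$, the transposed inequality gives $\mathbb E_{x'}\|\widehat J(\xi)\|_F^2\le\gamma(\xi)^2$. The second moments of $\widehat p(\xi)$ and $\widehat q(\xi)$ are also at most $\gamma(\xi)^2$. Hence
$$\mathbb ET\le4N\Gamma\le\frac{\theta}{18V}.$$
In particular, Lemma 2 applies almost surely, and Fourier inversion gives $p,q\le\Omega+T$.

The density $p$ depends only on $\ell$, and $q$ only on $x'$. Both have the same mean $\bar p$, the density of $g$ when both of its arguments are random. By independence and the Cauchy–Schwarz inequality,
$$\mathbb E\int_Gpq=\int_G\bar p^{\,2}\ge\frac1V.$$
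We can therefore fix $(\ell,x')$ with $T<\infty$ and
$$\int_Gpq\ge\frac1{2V}+\frac{9T}{\theta}.$$
The left side is at most $\Omega+T$, so
$$T\le\theta\Omega/8\qquad\text{and}\qquad p,q\le2\Omega.\tag{7}$$
Moreover, $pq$ is continuous and supported on a compact set of measure $V$. So there is a point $y$ with
$$p(y)q(y)\ge\frac1{2V^2}.\tag{8}$$

*Step 2: change of representative.* Let $S=I+\mathbb E_xA(x,x')$, and put
$$H^\star=S^{-1/2}HS^{-1/2},\qquad J^\star=S^{1/2}JS^{1/2}.$$
These satisfy (6) as well. We bound their Fourier coordinates in two ways.

First, let $A^\star=S^{-1/2}AS^{-1/2}$, so that $\mathbb E_xA^\star\preceq I$. For complex unit vectors $a$ and $b$, the Cauchy–Schwarz inequality gives
$$|a^*\widehat{H^\star}(\xi)b|\le\mathbb E_x\big[(a^*A^\star a)^{1/2}(b^*A^\star b)^{1/2}\big]\le1.$$
By the triangle inequality,
$$\|\widehat{J^\star}(\xi)\|_*\le\mathbb E_{\ell'}\operatorname{tr}(SB)=\mathbb E_{\ell'}\operatorname{tr}B+\mathbb E_{x,\ell'}\operatorname{tr}(AB)\le2.$$

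Second, $S\succeq I$ implies $\|\widehat{H^\star}\|_2\le\|\widehat H\|_F$. Hölder's inequality for Schatten norms, with exponents $4,2,4$, gives
$$\|\widehat{J^\star}\|_*\le\|S\|_F\|\widehat J\|_F\le2N\|\widehat J\|_F.$$

We use the first pair of bounds on $\Xi$ and the second pair off $\Xi$. Recall that $|\psi|\le\theta$ on $\Xi$ and $|\psi|\le8$ everywhere. Fourier inversion and (7) then give, for every $u\in G$,
$$\|H^\star(u)\|_2\le\Omega+T\le2\Omega,\qquad\Big\|\sum_{j=0}^sc_jH^\star(u+z_j)\Big\|_2\le\theta\Omega+8T\le2\theta\Omega,$$
$$\operatorname{tr}J^\star(u)\le2\Omega+2T\le4\Omega,\qquad\Big\|\sum_{j=0}^sc_jJ^\star(u-z_j)\Big\|_*\le2\theta\Omega+16T\le4\theta\Omega.$$

*Step 3: contradiction.* With $y$ as in (8), set
$$H_j=\frac{H^\star(y+z_j)}{2\Omega},\qquad J_j=\frac{J^\star(y-z_j)}{4\Omega}.$$
For $j\ge1$ we have $F(z_j)=0$. By (6) and (7), both $\operatorname{tr}(H_jJ_0)$ and $\operatorname{tr}(H_0J_j)$ are at most $4\Omega^2\varepsilon/(8\Omega^2)\le\theta^2$. All conditions of Proposition 2 now hold, so
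$$\operatorname{tr}\{H(y)J(y)\}\le640\,\Omega^2\theta^{3/2}.$$
On the other hand, (6), (8) and Assumption 3 give
$$\operatorname{tr}\{H(y)J(y)\}\ge\frac{F(0)-\theta^2}{2V^2}>640\,\Omega^2\theta^{3/2}.$$
This is a contradiction. ∎

### A.5 Proof of Theorem 2

Let $m=\lfloor n/2\rfloor\ge2$, and fix the last variable at zero if $n$ is odd. Put $K=10^5m^9$. Give $\mathcal X_0=\{0,1\}^m$ and $\mathcal L=\{0,\dots,K-1\}^m$ their uniform distributions, and set
$$g(x,\ell)=\ell^\top x,\qquad V=mK,\qquad F(w)=\frac{(w-1)(w-2)}{2m^2K^2}.$$
The function $F$ is nonnegative on $\mathbb Z$, and is at most $1/2$ for $|w|\le m(K-1)$. So Assumption 1 holds with $(z_1,z_2)=(1,2)$. Take $(c_1,c_2)=(-2,1)$, so that $|\psi(\xi)|=|1-e^{\mathrm i\xi}|^2\le\xi^2$.

Let $\phi(\xi)=K^{-1}\sum_{t=0}^{K-1}e^{\mathrm i\xi t}$. In a single coordinate, with $t$ uniform on $\{0,\dots,K-1\}$,
$$\mathbb E_t\Big|\frac{a_0+a_1e^{-\mathrm i\xi t}}2\Big|^2\le\frac{1+|\phi(\xi)|}2\cdot\frac{|a_0|^2+|a_1|^2}2.$$
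Operator norms multiply under tensor products. Hence (4) holds with $\gamma=\{(1+|\phi|)/2\}^{m/2}$.

Choose $\Xi=[-\pi m/K,\pi m/K]$, so that $\Omega=m/K$, and put $\theta=(\pi m/K)^2$. Off $\Xi$,
$$|\phi(\xi)|\le\frac1{K|\sin(\xi/2)|}\le\frac{\pi}{K|\xi|}\le\frac1m.$$
Thus Assumption 2 holds with $\Gamma\le2\cdot2^{-m/2}$.

Since $F(0)=(mK)^{-2}$ and $V\Omega=m^2$, we have
$$\frac{\theta^2+1280(V\Omega)^2\theta^{3/2}}{F(0)}=\frac{\pi^4m^6}{K^2}+\frac{1280\,\pi^3m^9}{K}<\frac12.$$
This verifies Assumption 3.

For each $(\ell,\ell')$, the function (2) is a quadratic polynomial in $(x,x')$ with values in $[0,1]$. Consider a relaxation of size $N$ with error at most $\theta^2=\pi^410^{-20}m^{-32}$. By Proposition 1, it yields factors of size $N+1$ satisfying (3) with $\varepsilon=\theta^2$. Theorem 1 gives
$$N+1>\frac{\theta\,2^{m/2}}{144\,mK}=\frac{\pi^2}{144}\,10^{-15}\,m^{-26}\,2^{m/2}.$$
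This proves the first statement.

Every quadratic polynomial on $\{0,1\}^n$ is an affine function of $xx^\top$. A lift of $\mathrm{COR}_n$ is therefore a relaxation with zero error, which proves the second statement. ∎

### A.6 Proof of Theorem 3

Robinson's form is
$$R(t_0,t_1,t_2,t_3)=\sum_{j=1}^3t_j^2(t_j-t_0)^2+2t_1t_2t_3(t_1+t_2+t_3-2t_0).$$
Make the invertible substitution $t_0=a_1+a_2+a_3-a_0$ and $t_j=a_j-a_0$ for $j\ge1$. It turns $R$ into
$$2\,(a_0^4+a_1^2a_2^2+a_1^2a_3^2+a_2^2a_3^2-4a_0a_1a_2a_3),$$
which is nonnegative by the arithmetic–geometric mean inequality [7, 22].

Give $\mathcal X_0=[0,1]^m$ and $\mathcal L=[0,1]^{3\times m}$ their uniform distributions. For $0<\delta\le1$, set
$$g(x,\ell)=\frac{\ell x}m\in[0,1]^3,\qquad V=1,\qquad F(w)=\frac{R(\delta,\,\delta-w_1,\,\delta-w_2,\,\delta-w_3)}{200}.$$
Denote the resulting matrix (2) by $M_\delta$.

**Lemma 3.** *There are absolute constants $C_1$ and $m_0$ such that the following holds for $m\ge m_0$ and $0<\varepsilon\le m^{-C_1}$. There is $\delta\in(0,1]$ such that any maps $A,B$ into $\mathbb S^N_+$ with $|\operatorname{tr}(AB)-M_\delta|\le\varepsilon$ everywhere have $N\ge2\varepsilon^{-m/1920}$.*

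*Proof.* Define $r$ by $10^{-72}r^{-120}=2\varepsilon$, and put
$$\delta=10^{-12}r^{-21},\qquad\theta=(r\delta)^3=10^{-36}r^{-60}.$$
Then $\theta^2=2\varepsilon$. If $C_1$ is large enough, then $r\ge\varepsilon^{-1/240}\ge(2\pi m)^2$.

The function $M_\delta$ is uniformly continuous. Partition the domains of $A$ and $B$ into finitely many small boxes, and replace each map on each box by its value at one point. The new maps are measurable, take finitely many values, and satisfy (3) with error $2\varepsilon=\theta^2$.

For $w\in[-1,1]^3$, bounding the terms of $R$ separately gives $F(w)\le76/200$. Also $F(0)=\delta^4/100$, and $F$ vanishes at the other seven points of $\{0,\delta\}^3$. This verifies Assumption 1. Give the point $\delta\omega$, for $\omega\in\{0,1\}^3$, the coefficient $(-1)^{\omega_1+\omega_2+\omega_3}$. Then
$$\psi(\xi)=\prod_{j=1}^3(1-e^{\mathrm i\delta\xi_j}).$$
On $\Xi=[-r,r]^3$ we have $|\psi|\le\theta$, and $\Omega\le r^3$.

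To verify (4), choose $j$ with $|\xi_j|=\|\xi\|_\infty$. Fix the other two rows of $\ell$, and absorb their phase into $a$. Enlarge the integral over row $j$ from $[0,1]^m$ to $\mathbb R^m$, and apply Plancherel's theorem. This gives (4) with
$$\gamma(\xi)=(2\pi m/\|\xi\|_\infty)^{m/2}.$$
For $m\ge8$, it follows that
$$\Gamma=\frac{24}{(2\pi)^3}\int_r^\infty t^2\Big(\frac{2\pi m}t\Big)^{m/2}dt\le r^3\Big(\frac{2\pi m}r\Big)^{m/2}\le r^{3-m/4}.$$
So Assumption 2 holds.

Finally,
$$\theta^2+1280\,\Omega^2\theta^{3/2}\le\delta^4\big(r^6\delta^2+1280\,r^{21/2}\delta^{1/2}\big)\le\delta^4\big(10^{-24}+1280\cdot10^{-6}\big)<F(0),$$
which is Assumption 3. Theorem 1 now gives $N>10^{-36}r^{m/4-63}/72$. For $m\ge m_0$, this is at least $2r^{m/8}\ge2\varepsilon^{-m/1920}$. ∎

To prove Theorem 3, take $m=\lfloor n/2\rfloor$. For each $(\ell,\ell')$, the function $M_\delta$ is a polynomial of degree at most four in $(x,x')$, with values in $[0,1]$. By Proposition 1, a relaxation of size $N$ and error at most $\varepsilon$ gives factors of size $N+1$ to which Lemma 3 applies. Hence $N\ge\varepsilon^{-m/1920}$. ∎

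### A.7 Proof of Corollary 1

Let $m=\lfloor(d-1)/2\rfloor$, and take $\delta$ from Lemma 3 for the accuracy $\varepsilon^{1/4}$. Put $b=(1,x,x')\in\mathbb R^d$, padded with a zero if necessary. Throughout, $C_2,C_3,\dots$ are absolute constants.

Fix $(\ell,\ell')$. Then $M_\delta=R(\Lambda b)/200$ for a linear map $\Lambda:\mathbb R^d\to\mathbb R^4$ whose norm is bounded by an absolute constant. So there is a real symmetric matrix $W_0$ with $\|W_0\|_2\le C_2$ and
$$\operatorname{tr}\{W_0(vv^\top\otimes vv^\top)\}=R(\Lambda v)/200\ge0\qquad\text{for all real }v.$$

Let $\Pi=2I-\mathrm{Swap}-ee^\top$, where $e=\sum_ie_i\otimes e_i$. Then $\|\Pi\|_2\le d+3$. For rank one projections $\rho$ and $\sigma$,
$$\kappa:=\operatorname{tr}\{\Pi(\rho\otimes\sigma)\}=\tfrac12\|\rho-\sigma\|_F^2+\tfrac12\|\rho^\top-\sigma\|_F^2.$$

We show that $\rho$ and $\sigma$ are close to a common real projection when $\kappa$ is small. Write $\rho=aa^*$. After adjusting the phase, $a=a'+\mathrm ia''$ with real orthogonal vectors satisfying $|a'|\ge|a''|$. For $v=a'/|a'|$,
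$$\|\rho-vv^\top\|_F^2=2|a''|^2\le4|a'|^2|a''|^2=\tfrac12\|\rho-\rho^\top\|_F^2\le2\kappa.$$
Also $\|\rho-\sigma\|_F^2\le2\kappa$. Differences of rank one projections have rank at most two, so
$$\|\rho\otimes\sigma-vv^\top\otimes vv^\top\|_*\le6\sqrt\kappa.$$

Set $W=W_0+\varepsilon^{-1/2}\Pi$. Then $\|W\|_2\le C_3d\,\varepsilon^{-1/2}$, and
$$\operatorname{tr}\{W(\rho\otimes\sigma)\}\ge\varepsilon^{-1/2}\kappa-6C_2\sqrt\kappa\ge-9C_2^2\,\varepsilon^{1/2}.$$
Apply Proposition 1 to the objective $W/(C_3d\,\varepsilon^{-1/2})$ and scale back. This gives factors of size $N+1$ whose traces are within $C_4d\,\varepsilon^{1/2}$ of $\operatorname{tr}\{W(\rho\otimes\sigma)\}$. The factor attached to $(\rho,\sigma)$ does not depend on $(\ell,\ell')$.

Now restrict to $\rho=\sigma=bb^\top/|b|^2$, where $\kappa=0$, and multiply the corresponding factor by $|b|^4\le d^2$. The resulting traces approximate $M_\delta$ within $C_4d^3\varepsilon^{1/2}$. If $\varepsilon\le d^{-C}$ with $C$ large enough, this is at most $\varepsilon^{1/4}$, and $\varepsilon^{1/4}\le m^{-C_1}$. Lemma 3 then gives $N\ge\varepsilon^{-m/7680}$. ∎
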